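\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{example}{Example}
\def\C{{\mathbb C}}
\def\D{{\mathbb D}}
\def\HH{{\mathbb H}}
\def\B{{\mathbb B}}
\def\cK{\mathcal K}
\def\cW{\mathcal W}
\def\cE{\mathcal E}
\def\cAK{\mathcal A(\mathcal K)^\infty}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[The scalar level of non-commutative interpolation]{The Scalar Level of Non-Commutative Carath\'eodory Interpolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{47A13, 47A57 (Primary). 47A25, 46L52, 32A38 (Secondary)}
\keywords{Carath\'eodory-Fej\'er interpolation, Matrix convex set, von Neumann's inequality, Schur-Agler class}

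\begin{abstract}
Non-commutative interpolation on a matrix convex set can solve the classical Carath\'eodory-Fej\'er problem on its scalar level only if its commuting tuples satisfy von Neumann's inequality. We prove that this inequality fails, with every constant, over every bounded convex domain in $\C^d$ for $d\ge3$, and over every bounded convex domain in $\C^2$ with a strongly pseudoconvex boundary point. The choice of matrix convex set is irrelevant. The same conclusion holds for bounded domains defined by matrix polynomials, convex or not. Among circled semialgebraic convex domains, only the disc and the bidisc admit the constant one.
\end{abstract}

\maketitle

\section{Introduction}
Let $\Omega\subset\C^d$ be a bounded circled convex domain. The Carath\'eodory-Fej\'er problem (CFP) on $\Omega$ asks for the least supremum norm of a holomorphic function on $\Omega$ with a given Taylor polynomial at $0$. On the unit disc $\D$ the answer is the norm of a Toeplitz matrix. On the bidisc the problem is also solved by operator theory, through the inequality of And\^o \cite{An} and the realization formula of Agler \cite{A}; see \cite{EPP}.

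These methods have been extended in two directions. Ambrozie and Timotin \cite{AT} and Ball and Bolotnikov \cite{BB} treat every domain $\{\|Q(x)\|<1\}$, where $Q$ is a matrix polynomial. Kalyuzhny\u{\i}-Verbovetzki\u{\i} \cite{KV} solved the CFP for free power series on the non-commutative polydisc, and Balasubramanian \cite{B} did so on every bounded circled matrix convex set. In both theories the norm of a function is a supremum over tuples of operators. The results apply to all of $H^\infty(\Omega)$ only if, on commuting tuples, this norm is controlled by the supremum over $\Omega$. That is von Neumann's inequality.

For the most familiar classes of tuples the inequality is false. Varopoulos \cite{V} showed that the constant one fails for three commuting contractions. Drury \cite{Dr} showed that every constant fails for commuting row contractions. These examples leave a basic question open, because a domain is the scalar level of many matrix convex sets and has many defining polynomials. A better choice might recover the classical theory, at least up to a constant. On the ball, for instance, one can require a tuple to be both a row and a column contraction. Such tuples are studied in \cite{DGK}, and by \cite{KM} they can violate the inequality with constant one. In one variable every choice works up to a constant, by the theorem of Delyon and Delyon \cite{DD} and Crouzeix \cite{Cr} on the numerical range. In several variables, constants depending on the size of the matrices are obtained in \cite{HRS} and \cite{K}, and constants depending on the degree in \cite{H}.

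The purpose of this article is to show that no choice works in dimension three or more, and that none works on a smoothly bounded domain in dimension two. For convex domains the inequality fails with every constant even for commuting matrices which are compressions of normal tuples with spectrum in $\Omega$. The polydisc is among the domains covered; there the existence of a constant is recorded as an open problem in \cite{HW}.

The proof compares two ways of adding up scales. On the ball the function $x_2\sum_k \pm 2^{k/2}x_1^{2^k}$ is bounded for every choice of signs, as is familiar from \cite{R}. We construct tuples for which each of $N$ such terms contributes much more than $1/N$. The tuples are of Foguel-Hankel type, as in the work of Peller \cite{Pe} and Pisier \cite{Pi} on the similarity problem. General convex domains are reached by the affine scaling method of Frankel \cite{F}.

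The plan is as follows. Section \ref{sec:main} contains the definitions and the main results. In Section \ref{sec:constant} the best constant is shown to be lower semicontinuous in the domain. The test functions and the matrices are built in Section \ref{sec:tools}, and are applied to two model situations in Section \ref{sec:models}. Section \ref{sec:scaling} treats arbitrary convex domains and the CFP, Section \ref{sec:one} the constant one, and Section \ref{sec:poly} domains defined by matrix polynomials. Section \ref{sec:examples} gives examples and describes the cases that remain.

\section{Matrix Convex Sets and Their Scalar Levels}\label{sec:main}
Throughout, $\HH$ is the open right half-plane, and a matrix $A$ is \emph{accretive} if $\re A\succeq0$. We write $\|f\|_\Omega=\sup_\Omega|f|$. For a commuting tuple $T$ of matrices, $f(T)$ is given by the holomorphic functional calculus.

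\subsection{The smallest matrix convex set}
A \emph{matrix convex set} $\cK=(\cK(n))$, with $\cK(n)\subset M_n^d$, is closed under direct sums and under conjugation by isometries. Its \emph{scalar level} is the convex set $\cK(1)$.

Given an open convex set $\Omega\subset\C^d$, let $\cW(\Omega)$ consist of the finite sums
\begin{equation}\label{eq:povm}
 T=\sum_k x^{(k)}\otimes P_k,\qquad x^{(k)}\in\Omega,\quad P_k\succeq0,\quad \sum_kP_k=I.
\end{equation}
These are the compressions of commuting normal tuples of matrices with spectrum in $\Omega$. Every matrix convex set with scalar level $\Omega$ contains $\cW(\Omega)$; see \cite{DDSS}. The joint eigenvalues of a commuting $T\in\cW(\Omega)$ lie in $\Omega$. The levelwise closure $\overline\cW(\Omega)$ contains all sums \eqref{eq:povm} with $x^{(k)}\in\overline\Omega$.

\begin{lemma}\label{lem:W}
Let $T\in\overline\cW(\Omega)$ and $x\in\Omega$.
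\begin{itemize}
\item[(i)] $(1-t)T+t\,x\otimes I\in\cW(\Omega)$ for $0<t\le1$.
\item[(ii)] If $\Omega+\overline\HH\nu\subset\Omega$ and $A$ is accretive, then $T+\nu\otimes A\in\overline\cW(\Omega)$.
\end{itemize}
\end{lemma}

\begin{proof}
Each level of $\cW(\Omega)$ is convex. A small tuple is the average of $2d$ small tuples, each having just one nonzero entry, which is normal. Hence $x\otimes I$ is an interior point of its level, and (i) follows.

If $A$ is normal and accretive, then $x\otimes I+t^{-1}\nu\otimes A\in\cW(\Omega)$. Combine this tuple with $T$, using the weights $t$ and $1-t$, and let $t\to0$. For a general accretive $A$, apply this step to $\re A$ and then to $i\im A$.
\end{proof}

\subsection{The non-commutative CFP}
Suppose that $\cK$ is open, bounded and circled, and contains a non-commutative neighborhood of $0$. These are the standing assumptions of \cite{B}. Let $\cAK$ be the algebra of free power series $F$ which converge on $\cK$ and have finite norm $\|F\|=\sup_{X\in\cK}\|F(X)\|$. For a free polynomial $P$ of degree at most $n$, put
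\[
 N_n(P)=\sup\{\|P(X)\|: X\in\cK,\ X^w=0\text{ for all words }w\text{ of length }n+1\}.
\]
We use two results of \cite{B}. First, some $F\in\cAK$ with $\|F\|=N_n(P)$ agrees with $P$ through degree $n$. Second, a sequence in $\cAK$ bounded by $M$ has a subsequence converging coefficientwise to an element of norm at most $M$.

Letting the variables of $F$ commute gives a bounded holomorphic function $F^{\rm ab}$ on $\cK(1)$. Comparing homogeneous parts shows that $F(X)=F^{\rm ab}(X)$ for commuting $X\in\cK$.

\subsection{The Main Results}
A matrix convex set $\cK$ with scalar level $\Omega$ satisfies \emph{von Neumann's inequality with constant $C$} if
\[
 \|p(X)\|\le C\,\|p\|_\Omega
\]
for all polynomials $p\in\C[x_1,\dots,x_d]$ and all commuting $X\in\cK$. A domain $\Omega\subset\C^d$ is said to have \emph{property} $(*)$ if either
\begin{itemize}
\item[(a)] $d\ge3$; or
\item[(b)] $d=2$, and $\partial\Omega$ is $C^2$ and strongly pseudoconvex near at least one point.
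\end{itemize}
Every bounded domain in $\C^2$ with $C^2$ boundary has property $(*)$: consider a boundary point farthest from the origin.

\begin{theorem}\label{thm:main}
Let $\Omega$ be a bounded convex domain with property $(*)$. Then no matrix convex set with scalar level $\Omega$ satisfies von Neumann's inequality with any constant.
\end{theorem}

\begin{corollary}\label{cor:cfp}
Let $\cK$ satisfy the assumptions of \cite{B}, and suppose that $\Omega=\cK(1)$ has property $(*)$.
\begin{itemize}
\item[(i)] Some function which is holomorphic on $\Omega$ and continuous on $\overline\Omega$ is not of the form $F^{\rm ab}$ with $F\in\cAK$.
\item[(ii)] For every $M$ there are $n$ and a polynomial $p$ of degree at most $n$, with $\|p\|_\Omega\le1$, such that $N_n(P)>M$ for every free polynomial $P$ of degree at most $n$ with $P^{\rm ab}=p$.
\end{itemize}
\end{corollary}

The next theorem covers, in particular, all unit balls of linear matrix pencils.

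\begin{theorem}\label{thm:one}
Let $\Omega\subset\C^d$ be a bounded, circled, convex, semialgebraic domain. Some matrix convex set with scalar level $\Omega$ satisfies von Neumann's inequality with constant one if and only if $\Omega$ is linearly equivalent to $\D$ or $\D^2$. If the inequality holds with some constant, then $d\le2$ and $\Omega=\{\max_j|\ell_j|<1\}$ for finitely many linear functionals $\ell_j$.
\end{theorem}

For algebraic domains convexity can be dropped.

\begin{theorem}\label{thm:poly}
Let $Q$ be a matrix of polynomials in $d$ variables. Suppose that $D_Q=\{x:\|Q(x)\|<1\}$ is nonempty and bounded and has property $(*)$. Then for every $M$ there are a polynomial $p$ and a commuting tuple $T$ of matrices such that
\[
 \|p\|_{D_Q}\le1,\qquad \|Q(T)\|<1,\qquad \|p(T)\|>M.
\]
\end{theorem}

By the uniform boundedness principle, some $f\in H^\infty(D_Q)$ is then unbounded on these tuples. No nonzero multiple of $f$ lies in the Schur-Agler class of \cite{AT,BB}.

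\section{The Constant $C(\Omega)$}\label{sec:constant}
Scaling produces unbounded domains, on which polynomials are of no use as test functions. This section introduces a substitute. Call an open convex set $\Omega\ne\emptyset$ \emph{proper} if it contains no complex affine line.

Let $\cE(\Omega)$ be the algebra of functions $g(\ell_1,\dots,\ell_m)$, where the $\ell_i$ are complex affine functions with $\re\ell_i\ge0$ on $\Omega$, and $g$ is holomorphic near $\overline\HH^m$ and bounded on $\overline\HH^m$. Define $C(\Omega)\in[1,\infty]$ to be the least constant such that
\begin{equation}\label{eq:C}
 \|f(T)\|\le C(\Omega)\|f\|_\Omega\qquad(f\in\cE(\Omega),\ T\in\cW(\Omega)\text{ commuting}).
\end{equation}
By Lemma \ref{lem:W}(i), the inequality extends to commuting $T\in\overline\cW(\Omega)$. The constant is invariant under complex affine isomorphisms, and $C(\Omega_1)\le C(\Omega_1\times\Omega_2)$.

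Write $\Omega_j\to\Omega$ if, with a common interior point taken as origin, the Minkowski functionals of the convex domains $\Omega_j$ converge pointwise to that of $\Omega$. The convergence is then locally uniform. It holds whenever each point of $\Omega$ is eventually in $\Omega_j$ and each point outside $\overline\Omega$ is eventually outside $\Omega_j$. It is preserved by taking the product with a fixed domain.

\begin{lemma}\label{lem:limit}
If $\Omega_j\to\Omega$ and $\Omega$ is proper, then $C(\Omega)\le\liminf C(\Omega_j)$.
\end{lemma}

\begin{proof}
The Minkowski functionals are the support functions of the polar sets, so the polar sets converge in the Hausdorff metric. Consequently each affine $\ell$ with $\re\ell\ge0$ on $\Omega$ is a limit of affine functions $\ell^{(j)}$ with $\re\ell^{(j)}\ge0$ on $\Omega_j$. Since $\Omega$ is proper, there are $d$ such functions $h_1,\dots,h_d$ with linearly independent linear parts.

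Let $f=g(\ell_1,\dots,\ell_m)\in\cE(\Omega)$ and $\epsilon>0$, and put
\[
 f_j=g(\ell^{(j)}_1,\dots,\ell^{(j)}_m)\prod_{i=1}^d\bigl(1+\epsilon h_i^{(j)}\bigr)^{-1}\in\cE(\Omega_j),
 \qquad \chi=\prod_{i=1}^d(1+\epsilon h_i)^{-1}.
\]
Let $x_j\in\Omega_j$. Along a subsequence with $x_j\to\infty$ we have $f_j(x_j)\to0$. Along one with $x_j\to x$ we have $x\in\overline\Omega$ and $f_j(x_j)\to\chi(x)f(x)$. Thus $\limsup\|f_j\|_{\Omega_j}\le\|f\|_\Omega$.

A commuting $T\in\cW(\Omega)$ involves only finitely many points of $\Omega$, so it lies in $\cW(\Omega_j)$ for large $j$. Also $f_j(T)\to\chi(T)f(T)$. Hence $\|\chi(T)f(T)\|\le\|f\|_\Omega\liminf C(\Omega_j)$. Now let $\epsilon\to0$.
\end{proof}

\section{Test Functions and Hankel Matrices}\label{sec:tools}
This section supplies the two ingredients of the counterexamples.

\subsection{Bounded lacunary sums}\label{sub:tests}
Let $d\ge2$, let $D\subset\C^{d-1}$ be a convex domain containing $0$, and let $\varphi:D\to[0,\infty)$ be convex with $\varphi(0)=0$. Assume that
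\begin{equation}\label{eq:graph}
 \Omega_\varphi=\{(z,w)\in\C\times D:\re z>\varphi(w)\}
\end{equation}
is proper. For $\delta\ge0$ let
\[
 S_\delta=\{w:(\delta,w)\in\overline{\Omega_\varphi}\},\qquad B_\delta=\{\xi:\overline\D\,\xi\subset S_\delta\}.
\]
The sets $B_\delta$ are absolutely convex, and are compact because $\Omega_\varphi$ is proper. They are neighborhoods of $0$ for $\delta>0$, and they decrease to $B_0$ as $\delta\downarrow0$. Fix a linear functional $\lambda\ne0$ on $\C^{d-1}$ and set
\[
 \rho(\delta)=\max_{B_\delta}|\lambda|.
\]

\begin{lemma}\label{lem:tests}
Suppose $\delta_1,\dots,\delta_N>0$ satisfy $\rho(\delta_{k+1})\le\rho(\delta_k)/2$, and put $\tau_k=4d/\delta_k$. There are entire functions $f_k\in\cE(\Omega_\varphi)$ such that
\[
 f_k(z,w)=\frac{\lambda(w)}{\rho(\delta_k)}\,e^{-\tau_kz}+O(|w|^2)
 \qquad\text{and}\qquad \sum_{k=1}^N|f_k|\le 4\cdot6^{4d}\ \text{ on }\Omega_\varphi .
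\]
\end{lemma}

\begin{proof}
Fix $k$ and write $\delta=\delta_k$. Let $\Pi$ be the compact set of linear functionals $\mu$ with $\re\mu\ge-1$ on $S_\delta$. By the bipolar theorem, $B_\delta=\{\xi:|\mu(\xi)|\le1\text{ for all }\mu\in\Pi\}$. A second application of that theorem, followed by Carath\'eodory's theorem on convex hulls, gives
\[
 \frac{\lambda}{\rho(\delta)}=\sum_{i=1}^{2d}c_i\mu_i,\qquad \mu_i\in\Pi,\quad\sum_i|c_i|\le1.
\]

Let $\mu\in\Pi$ and $(z,w)\in\Omega_\varphi$. By convexity, $\min(1,\delta/\re z)\,w\in S_\delta$. Hence both $\ell_0=z/\delta$ and $\ell_1=1+z/\delta+\mu(w)$ have nonnegative real part on $\Omega_\varphi$. Define
\[
 g_\mu=e^{-z/\delta}\int_0^1e^{-s\mu(w)}\,ds=\int_0^1e^{s}e^{-s\ell_1-(1-s)\ell_0}\,ds .
\]
Then $\mu g_\mu=e^{-\ell_0}-e^{1-\ell_1}$. So $g_\mu$ and $\mu g_\mu$ lie in $\cE(\Omega_\varphi)$, and $(1+|\mu|)|g_\mu|\le2e<6$ on $\Omega_\varphi$. Put
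\[
 f_k=\frac{\lambda}{\rho(\delta)}\prod_{i=1}^{2d}g_{\mu_i}^2\in\cE(\Omega_\varphi).
\]
This function has the required expansion in $w$. The number $s_k=|\lambda(w)|/\rho(\delta_k)$ is at most $\max_i|\mu_i(w)|$. Therefore
\[
 |f_k|\le6^{4d}\frac{s_k}{(1+s_k)^2}\le6^{4d}\min(s_k,s_k^{-1}).
\]
Since $s_{k+1}\ge2s_k$, these minima have sum at most $4$.
\end{proof}

\subsection{Weighted shifts}\label{sub:shifts}
Let $R$ be a large parameter and $L=\lfloor R^{2/3}\rfloor$. For $t>0$ write
\[
 [t]=\lfloor tR\rfloor+L,
\]
so that $[t]/R\to t$ as $R\to\infty$. Let $s\in\{1,2\}$. Let $\Gamma=\prod_{i=1}^s\{0,1,\dots,m_i\}$ with all $m_i\ge L$, and let $\gamma:\Gamma\to(0,1]$ be nonincreasing in each variable.

Denote the standard basis of $\ell^2(\Gamma)$ by $(e_\alpha)$. Put $u_\alpha=\gamma(\alpha)e_\alpha$ and $v_\alpha=\gamma(\alpha)^{-1}e_\alpha$, both understood to be zero for $\alpha\notin\Gamma$. With $1_i$ the $i$-th unit multi-index and $\beta\in\Gamma$, define
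\[
 Z_iu_\alpha=u_{\alpha+1_i},\qquad A_i=R(I-Z_i),\qquad H_\beta u_\alpha=v_{\beta-\alpha}.
\]
Thus
\begin{equation}\label{eq:entries}
 H_\beta e_\alpha=\frac{e_{\beta-\alpha}}{\gamma(\alpha)\gamma(\beta-\alpha)}\quad\text{if }\alpha\le\beta,
\end{equation}
and $H_\beta e_\alpha=0$ otherwise.

\begin{lemma}\label{lem:shifts}
\begin{itemize}
\item[(i)] The $A_i$ are commuting accretive matrices with spectrum $\{R\}$, and $H_\beta A_i=A_i^*H_\beta$.
\item[(ii)] Suppose that $\kappa:\Gamma\to[0,R/2]$ and that $\gamma(\alpha+1_1)\le e^{-\kappa(\alpha)/R}\gamma(\alpha)$ whenever $\alpha,\alpha+1_1\in\Gamma$. Then $\re A_1\succeq\frac12\diag\kappa$.
\item[(iii)] There is a unit vector $u$ such that $\langle H_\beta e^{-t\cdot A}u,u\rangle\ge0$ for all $\beta\in\Gamma$ and $t\in(0,\infty)^s$. If $\beta=([t_1],\dots,[t_s])$, this number is at least $1-o(1)$ as $R\to\infty$ with $t$ fixed, uniformly in $\gamma$.
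\end{itemize}
\end{lemma}

\begin{proof}
The $Z_i$ are commuting nilpotent contractions. The bases $(u_\alpha)$ and $(v_\alpha)$ are dual, so $Z_i^*v_\alpha=v_{\alpha-1_i}$. Hence $H_\beta Z_i=Z_i^*H_\beta$, which proves (i).

For (ii), use $2\re(I-Z_1)\succeq I-Z_1^*Z_1$. The right side is diagonal, with entries at least $1-e^{-2\kappa(\alpha)/R}\ge\kappa(\alpha)/R$.

For (iii), let $u=L^{-s/2}\sum e_\alpha$, the sum being over $\{0,\dots,L-1\}^s$. We have $e^{-t\cdot A}=\mathbb E\,Z^J$, where the $J_i$ are independent Poisson variables with means $t_iR$. The entry $\langle H_\beta Z^Je_\alpha,e_{\alpha'}\rangle$ is at least $1$ if $\alpha+\alpha'+J=\beta$, and is $0$ otherwise. If $\beta_i=[t_i]$, at least $L-1-|J_i-t_iR|$ pairs $(\alpha_i,\alpha_i')$ satisfy the $i$-th equation. Since $\mathbb E|J_i-t_iR|\le\sqrt{t_iR}=o(L)$, the claim follows.
\end{proof}

\section{Two Model Domains}\label{sec:models}
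The first proposition concerns a smooth boundary point which does not lie inside a flat face.

\begin{proposition}\label{prop:curved}
Let $\Omega_\varphi$ be as in Subsection \ref{sub:tests}. Suppose that $\varphi(w)\le c|w|^2$ near $0$, and that $\varphi$ does not vanish identically on any neighborhood of $0$. Then $C(\Omega_\varphi)=\infty$.

More precisely, $\|f(T)\|/\|f\|_{\Omega_\varphi}$ is unbounded over $f\in\cE(\Omega_\varphi)$ with $f(z,0)=0$ and commuting $T=(T_z,T_w)\in\overline\cW(\Omega_\varphi)$ such that $T$ has one-point spectrum and all products of two entries of $T_w$ vanish.
\end{proposition}

\begin{proof}
\emph{Step 1: the scales.} The absolutely convex set $B_0$ has empty interior, so we can choose $\lambda\ne0$ vanishing on it. Then $\rho(\delta)\to0$ as $\delta\to0$, while $\rho(\delta)\ge c'\sqrt\delta$ for small $\delta$, with $c'>0$. Fix $N\ge2$. There are arbitrarily small $\delta$ with
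\begin{equation}\label{eq:good}
 \rho(\delta/N)\ge N^{-2/3}\rho(\delta).
\end{equation}
Otherwise $\rho(\delta N^{-j})\le N^{-2j/3}\rho(\delta)$ for some $\delta$ and all $j$, contrary to the lower bound.

Given such a $\delta$, take $\xi'\in B_{\delta/N}$ with $\lambda(\xi')=\rho(\delta/N)$, and let $\xi''$ be the nearest point of $B_0$. Then $\xi=(\xi'-\xi'')/2$ lies in $B_{\delta/N}$ and satisfies $\lambda(\xi)=\rho(\delta/N)/2$. Moreover $\xi\to0$ as $\delta\to0$. We can therefore choose successively $\delta_1>\dots>\delta_N$ and $\xi_k\in B_{\delta_k/N}$ such that
\begin{equation}\label{eq:xi}
 \lambda(\xi_k)\ge\tfrac12N^{-2/3}\rho(\delta_k)
\end{equation}
and, for $k\ge2$,
\[
 \rho(\delta_k)\le\tfrac12\rho(\delta_{k-1}),\qquad N\xi_k\in B_{\delta_{k-1}/N}.
\]
Let $f=\sum_kf_k$ and $\tau_k=4d/\delta_k$ be as in Lemma \ref{lem:tests}.

\emph{Step 2: the tuple.} Use Subsection \ref{sub:shifts} with $s=1$, $n_k=[\tau_k]$ and $\Gamma=\{0,\dots,n_N\}$. Take $R$ so large that $n_k+1\le2\tau_kR$ for all $k$. Let
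\[
 G_1=\{0,\dots,n_1\},\qquad G_k=\{n:n_{k-1}<n<n_k-n_{k-1}\}\quad(k\ge2).
\]
These sets are disjoint. For $0\le n\le n_k$ put
\[
 (\theta_{k,n},\epsilon_{k,n})=
 \begin{cases}(1,\ \delta_k/N)&\text{if }n\in G_k,\\ (1/N,\ \delta_{k-1}/N)&\text{otherwise.}\end{cases}
\]
Both numbers are invariant under $n\mapsto n_k-n$. Below, sums over $k$ for fixed $n$ run over those $k$ with $n\le n_k$. By construction,
\begin{equation}\label{eq:theta}
 \xi_k/\theta_{k,n}\in B_{\epsilon_{k,n}},\qquad\sum_k\theta_{k,n}\le2 .
\end{equation}
Set $\kappa(n)=\sum_k\theta_{k,n}\epsilon_{k,n}$. Then $\kappa\le2\delta_1\le R/2$ for large $R$, and
\[
 \sum_n\kappa(n)\le\sum_{k=1}^N\frac{(n_k+1)\delta_k}N+\sum_{k=2}^N\frac{2(n_{k-1}+1)\delta_{k-1}}{N^2}\le16dR .
\]
Take $\gamma(n)=\exp\bigl(-R^{-1}\sum_{i<n}\kappa(i)\bigr)$, so that $\gamma\ge e^{-16d}$. With $A=A_1$ and $\eta=\frac12e^{-32d}$, define on $\ell^2(\Gamma)\oplus\ell^2(\Gamma)$
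\[
 T_z=\begin{pmatrix}A^*&0\\0&A\end{pmatrix},\qquad
 T_w=\eta\sum_{k=1}^N\xi_k\otimes\begin{pmatrix}0&H_{n_k}\\0&0\end{pmatrix}.
\]
By Lemma \ref{lem:shifts}(i), this is a commuting tuple of the asserted form.

\emph{Step 3: $T\in\overline\cW(\Omega_\varphi)$.} By \eqref{eq:entries}, $\eta H_{n_k}e_n=h_{k,n}e_{n_k-n}$, where $0<h_{k,n}\le\frac12$ and $h_{k,n}=h_{k,n_k-n}$. For $0\le n\le n_k$ and $\omega^4=1$, put
\[
 P_{k,n,\omega}=\tfrac14\theta_{k,n}h_{k,n}\,yy^*,\quad\text{where } y=\bar\omega e_{n_k-n}\oplus e_n,
\]
and attach this positive matrix to the point $(\epsilon_{k,n},\,\omega\xi_k/\theta_{k,n})$. By \eqref{eq:theta}, the point lies in $\overline{\Omega_\varphi}$.

The sum of all the $P_{k,n,\omega}$ is diagonal, with entries $\sum_k\theta_{k,n}h_{k,n}\le1$. Attach the rest of the identity to the point $(0,0)$. The resulting combination \eqref{eq:povm} equals $(\Delta\oplus\Delta,\,T_w)$, where $\Delta$ is diagonal with entries
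\[
 \sum_k\theta_{k,n}h_{k,n}\epsilon_{k,n}\le\tfrac12\kappa(n).
\]
By Lemma \ref{lem:shifts}(ii), $T_z-(\Delta\oplus\Delta)$ is accretive. Lemma \ref{lem:W}(ii), with $\nu=(1,0)$, now gives $T\in\overline\cW(\Omega_\varphi)$.

\emph{Step 4: the estimate.} Terms of order two in $w$ vanish at $T$. So the upper right corner of $f(T)$ is
\[
 \eta\sum_{j,k}\frac{\lambda(\xi_j)}{\rho(\delta_k)}\,H_{n_j}e^{-\tau_kA}.
\]
Test it on the vector $u$ of Lemma \ref{lem:shifts}(iii). All terms are nonnegative. Keeping those with $j=k$ and using \eqref{eq:xi}, we obtain
\[
 \liminf_{R\to\infty}\|f(T)\|\ge\tfrac12\eta N^{1/3}.
\]
Neither $\eta$ nor the bound $\|f\|_{\Omega_\varphi}\le4\cdot6^{4d}$ depends on $N$.
\end{proof}

At the corner $\varphi(w)=|\re w|$ the function $\rho$ is linear and \eqref{eq:good} fails, as it must by And\^o's theorem. One more variable makes up for this.

\begin{proposition}\label{prop:corner}
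$C(\HH^3)=\infty$. It suffices to use triples with one-point spectrum.
\end{proposition}

\begin{proof}
In the coordinates $(x_1,x_2,x_3)=(z+w,z-w,y)$ the domain is $\Omega_\varphi\times\HH$, with $\varphi(w)=|\re w|$. For $\lambda(w)=w$ we have $\rho(\delta)=\delta$. Lemma \ref{lem:tests}, with $\delta_k=2^{-k}$ and $\tau_k=2^{k+3}$, gives functions $f_k=2^kwe^{-\tau_kz}+O(|w|^2)$. Put $\sigma_k=4^{-k}$ and
\[
 f=\sum_{k=1}^Nf_k(z,w)e^{-\sigma_ky}.
\]
Then $f\in\cE(\Omega_\varphi\times\HH)$, and its supremum is at most $4\cdot6^8$.

Use Subsection \ref{sub:shifts} with $s=2$. Let $n_k=[\tau_k]$, $a_k=[\sigma_k]$, $\beta_k=(n_k,a_k)$ and $\Gamma=\{0,\dots,n_N\}\times\{0,\dots,a_1\}$. For large $R$ we have $n_k+1\le2^{k+4}R$ and $a_{k+1}<a_k/2$. Put
\[
 k(a)=\max\{k:a\le a_k\},\qquad\psi_k(n)=\min\Bigl(1,\frac n{n_k+1}\Bigr),
\]
\[
 \gamma(n,a)=\exp\Bigl(-\psi_{k(a)}(n)-\frac1N\sum_{k=1}^N\psi_k(n)\Bigr).
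\]
Since $k(a)$ is nonincreasing in $a$ and $\psi_k$ is nonincreasing in $k$, the weight $\gamma$ is nonincreasing in both variables. Also $\gamma\ge e^{-2}$. The hypothesis of Lemma \ref{lem:shifts}(ii) holds with $\kappa=\sum_k\kappa_k$, where
\[
 \kappa_k(n,a)=2^{-k-4}\,\mathbf 1_{\{n\le n_k\}}\Bigl(\frac1N+\mathbf 1_{\{k(a)=k\}}\Bigr).
\]
With $\eta=e^{-4}/16$, define $H=\eta N^{-1/2}\sum_k2^{-k}H_{\beta_k}$ and
\[
 T_z=\begin{pmatrix}A_1^*&0\\0&A_1\end{pmatrix},\quad
 T_w=\begin{pmatrix}0&H\\0&0\end{pmatrix},\quad
 T_y=\begin{pmatrix}A_2^*&0\\0&A_2\end{pmatrix}.
\]
These matrices commute, and $T_y$ is accretive.

Suppose $\alpha+\alpha'=\beta_k$. One of $\alpha,\alpha'$ has second coordinate $a\in[a_k/2,a_k]$, and then $k(a)=k$. Hence $\kappa_k(\alpha)\kappa_k(\alpha')\ge2^{-2k-8}/N$. By \eqref{eq:entries}, the $(\alpha',\alpha)$ entry of the $k$-th term of $H$ is at most
\[
 e^4\eta N^{-1/2}2^{-k}\le\sqrt{\kappa_k(\alpha)\kappa_k(\alpha')}.
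\]
Consequently, for all vectors $x$ and $x'$,
\[
 |\langle Hx,x'\rangle|\le\frac12\sum_\alpha\kappa(\alpha)\bigl(|x_\alpha|^2+|x'_\alpha|^2\bigr)\le\re\langle A_1x,x\rangle+\re\langle A_1x',x'\rangle .
\]
So $T_z\pm T_w$ are accretive. By Lemma \ref{lem:W}(ii), applied three times starting from the zero tuple, every accretive triple lies in $\overline\cW(\HH^3)$.

The upper right corner of $f(T)$ is $\sum_k2^kHe^{-\tau_kA_1-\sigma_kA_2}$. Lemma \ref{lem:shifts}(iii) gives $\liminf_{R\to\infty}\|f(T)\|\ge\eta\sqrt N$, and $N$ is arbitrary.
\end{proof}

\section{Convex Domains and the CFP}\label{sec:scaling}
We now reduce an arbitrary convex domain to the two models by splitting off one half-plane at a time. A domain in $\C^0$ is understood to be a point.

\begin{lemma}\label{lem:split}
Let $G$ and $\Omega\subset\C^d$, $d\ge1$, be proper convex domains with $C(G\times\Omega)<\infty$. There is a proper convex domain $F\subset\C^{d-1}$ with $C(G\times\HH\times F)<\infty$.
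\end{lemma}

\begin{proof}
Choose $a\in\Omega$ and a nearest boundary point $x_0$. Put $\nu=a-x_0$ and $a_j=x_0+\nu/j$. The set
\[
 E_j=\{\xi:a_j+\overline\D\,\xi\subset\overline\Omega\}
\]
is the closed unit ball of a norm. By John's theorem there is a complex linear map $\Phi_j$ such that $\Phi_jE_j$ lies between the Euclidean balls of radii $1$ and $\sqrt d$. The Minkowski functional $p_j$ of $\Omega_j=\Phi_j(\Omega-a_j)$ therefore satisfies
\[
 |x|/\sqrt d\le\max_{|\omega|=1}p_j(\omega x)\le|x| .
\]
Along a subsequence $p_j\to p$, and $\Omega'=\{p<1\}$ is a proper convex domain with $\Omega_j\to\Omega'$.

The open ball with center $a$ and radius $|\nu|$ lies in $\Omega$. This has two consequences. First, $\nu/j\in\partial E_j$, so we may assume that $\Phi_j(\nu/j)\to\nu'\ne0$. Second, for each $t\in\overline\HH$ the point $a_j+t\nu/j$ lies in $\Omega$ when $j$ is large. Thus $p(t\nu')\le1$ for all $t\in\overline\HH$, and so $p(t\nu')=0$ by homogeneity. Hence $\Omega'+\overline\HH\nu'\subset\Omega'$. By Lemma \ref{lem:limit}, $C(G\times\Omega')<\infty$.

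If $d=1$, then $\Omega'$ is a half-plane and we are done. Otherwise, in coordinates with $\nu'=(1,0)$, the domain $\Omega'$ has the form \eqref{eq:graph} for a finite convex function $\varphi$ on a convex domain $D$. By Alexandrov's theorem, $\varphi$ has a second order Taylor expansion at some point. After a translation and a substitution $z\mapsto z-\ell(w)$, with $\ell$ complex affine, we have $\varphi\ge0$ on $D$ and $\varphi(w)\le c|w|^2$ near $0$.

Since $C(\Omega_\varphi)<\infty$, Proposition \ref{prop:curved} shows that $\varphi$ vanishes near $0$. Let $F$ be the interior of $\{\varphi=0\}$. It is proper, because $\{1\}\times F\subset\Omega_\varphi$. The domains $\Omega_{j\varphi}$ are affinely equivalent to $\Omega_\varphi$ and converge to $\HH\times F$. Apply Lemma \ref{lem:limit} once more.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We claim that $C(\Omega)=\infty$. If $d\ge3$ and $C(\Omega)<\infty$, three applications of Lemma \ref{lem:split} give $C(\HH^3\times F)<\infty$ for some $F$. This contradicts Proposition \ref{prop:corner}.

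If $d=2$, choose affine coordinates centered at the strongly pseudoconvex point. Locally $\Omega=\{\re z>\psi(\im z,w)\}$, where $\psi\ge0$ is $C^2$ and $\psi(0,0)=0$. Then $\psi(0,w)=q(w)+o(|w|^2)$ for a real quadratic form $q\ge0$, and $q\ne0$ because the Levi form is not zero. The images of $\Omega$ under $(z,w)\mapsto(j^2z,jw)$ converge to the proper domain $\Omega_q$. The claim follows from Lemma \ref{lem:limit} and Proposition \ref{prop:curved}.

Each $f\in\cE(\Omega)$ is holomorphic near the compact convex set $\overline\Omega$, so it is a uniform limit of polynomials on a neighborhood of that set. Thus $\cW(\Omega)$ satisfies von Neumann's inequality with no constant. The same is then true of every matrix convex set containing $\cW(\Omega)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cfp}]
The maps $f\mapsto f(X)$, for commuting $X\in\cK$, are bounded on the uniform closure of the polynomials on $\overline\Omega$. By Theorem \ref{thm:main} they are not uniformly bounded. So $\sup_X\|f(X)\|=\infty$ for some $f$ in this closure, and such an $f$ is not of the form $F^{\rm ab}$. This proves (i).

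For (ii), choose $p$ and a commuting $X\in\cK$ with $\|p\|_\Omega\le1$ and $\|p(X)\|>M$. Suppose that for every $n\ge\deg p$ there is a $P_n$ of degree at most $n$ with $P_n^{\rm ab}=p$ and $N_n(P_n)\le M$. The two results quoted from \cite{B} then give $F\in\cAK$ with $\|F\|\le M$ and $F^{\rm ab}=p$. But $F(X)=p(X)$, a contradiction.
\end{proof}

\section{The Constant One}\label{sec:one}
\begin{proof}[Proof of Theorem \ref{thm:one}]
On $\D$ and $\D^2$ the non-commutative polydisc has constant one, by the theorems of von Neumann and And\^o. Conversely, suppose that some constant works for $\Omega$. Theorem \ref{thm:main} gives $d\le2$. The case $d=1$ is trivial, so let $d=2$.

Let $\mathsf n$ be the norm with unit ball $\Omega$. It is semialgebraic, so it is $C^2$ on a dense open set which is invariant under scalar multiplication and has finitely many components \cite{BCR}. By Theorem \ref{thm:main}, the Levi form of $\partial\Omega$ vanishes there. This means that $\log\mathsf n$ is pluriharmonic. So locally $\mathsf n=|g|$, with $g$ holomorphic and homogeneous of degree one.

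Fix a point $x$ of this set and $\xi\ne0$ with $dg(x)\xi=0$. For $|\omega|=1$, the second derivative of $\mathsf n$ at $x$ in the direction $\omega\xi$ is $\re\bigl(\omega^2\,\bar g\,d^2g(\xi,\xi)\bigr)/|g|$. It is nonnegative for every $\omega$, so $d^2g(\xi,\xi)=0$. By homogeneity $d^2g(x,\cdot)=0$. Hence $g$ is linear. On each component, therefore, $\mathsf n=|\ell_j|$ for one linear functional $\ell_j$, and $|\ell_j|\le\mathsf n$ everywhere by convexity. By density, $\mathsf n=\max_j|\ell_j|$.

Now suppose that the constant is one. Discard redundant functionals and choose coordinates with $\ell_1(x)=x_1$. The set
\[
 F=\{w\in\C:|\ell_j(1,w)|<1\text{ for all }j\ge2\}
\]
is a nonempty intersection of finitely many discs. We show that it equals one of them.

If not, $F$ has a corner. After an affine change of the variable $w$, the corner is at $0$ and its tangent cone is the sector $\{|\arg w|<\alpha\}$, with $\alpha<\pi/2$. Choose $t$ with $4\alpha/\pi<t<2\sin\alpha$, and let
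\[
 Y=\epsilon\begin{pmatrix}1&t\\0&1\end{pmatrix}.
\]
For small $\epsilon$, the numerical range of $Y$ lies in a triangle with vertices in $F$. The barycentric coordinates of $Y$ are then positive matrices, so $Y\in\cW(F)$. A conformal map $h$ of the sector onto $\D$ with $h(\epsilon)=0$ has $\|h(Y)\|=\pi t/(4\alpha)>1$. Approximating $h$, we get a polynomial $q$ with $\|q\|_F\le1<\|q(Y)\|$.

Return to the original variable $w$. The commuting pair $(I,Y)$ lies in $\overline\cW(\Omega)$. The polynomials $p_n=\bigl(\frac{1+x_1}2\bigr)^nq(x_2)$ satisfy $p_n(I,Y)=q(Y)$ and $\limsup\|p_n\|_\Omega\le1$. By Lemma \ref{lem:W}(i), this contradicts the inequality with constant one.

Hence, say, $F=\{w:|\ell_2(1,w)|<1\}$. Then $\overline\Omega$ contains $\{\ell_1=1,\ |\ell_2|\le1\}$. Being circled and convex, $\Omega$ is the bidisc $\{|\ell_1|<1,\ |\ell_2|<1\}$.
\end{proof}

\section{Domains Defined by a Matrix Polynomial}\label{sec:poly}
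In this section the two models are located inside $D_Q$. The splitting argument leads from $\C^d$ to algebraic subvarieties, so we work with those from the start.

Adding zero rows and columns when convenient, assume that $Q$ is square. Let $\B$ denote the open unit ball of matrices of that size. Let $V\subset\C^d$ be an irreducible algebraic set. Call $(V,Q)$ \emph{admissible} if $O=\{x\in V:\|Q(x)\|<1\}$ is nonempty and bounded. A \emph{tuple at} a regular point $x\in V$ is a tuple $\Psi(Y)$, where $\Psi$ is a local holomorphic parametrization of $V$ and $Y$ is a commuting tuple of matrices with spectrum $\{\Psi^{-1}(x)\}$. We call $Y$ its \emph{coordinates}.

\subsection{Generic boundary points}\label{sub:generic}
Let $(V,Q)$ be admissible with $\dim V\ge1$, and let $U$ be a nonempty Zariski open set of regular points of $V$. Then $U$ is connected, unbounded and dense in $V$. So the boundary of $O\cap U$ in $U$ separates $U$, and is a semialgebraic set of real codimension one. By stratification \cite{BCR}, it has a relatively open piece $\Sigma$ with three properties: $\Sigma$ is a real analytic hypersurface, $O$ contains one side of $\Sigma$, and the projection $E(x)$ onto $\ker(I-Q(x)^*Q(x))$ has constant rank $k\ge1$ on $\Sigma$.

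Fix $x_0\in\Sigma$. After multiplying $Q$ by constant unitaries we have
\begin{equation}\label{eq:normal}
 Q=\begin{pmatrix}a&b\\c&e\end{pmatrix},\qquad Q(x_0)=\begin{pmatrix}I_k&0\\0&e_0\end{pmatrix},\qquad\|e_0\|<1 .
\end{equation}
Differentiating $(I-Q^*Q)E=0$ along $\Sigma$ gives
\begin{equation}\label{eq:diff}
 (I-Q^*Q)\dot E=(\dot Q^*Q+Q^*\dot Q)E .
\end{equation}
Multiplying on the left by $E$ shows that $\re\dot a=0$ at $x_0$. So the complex linear map $da$ vanishes on the complex tangent space of $\Sigma$. It is therefore a Hermitian matrix times a linear form whose real part defines $T_{x_0}\Sigma$. Hopf's lemma, applied to the functions $\re(1-v^*av)$ for unit vectors $v$, shows that this matrix is definite. With $z=1-a_{11}$ we conclude that, on $T_{x_0}V$,
\begin{equation}\label{eq:P}
 dz\ne0,\qquad da=-P\,dz,\qquad P\succ0 .
\end{equation}
Call $x_0$ \emph{curved} if $db$ or $dc$ is nonzero on the complex tangent space of $\Sigma$ at $x_0$.

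\begin{lemma}\label{lem:curvedQ}
If $x_0$ is curved, then for every $M$ there are a holomorphic $F:\B\to\overline\D$ and a tuple $T$ at a point of $U$ with $\|Q(T)\|<1$ and $\|F(Q(T))\|>M$.
\end{lemma}

\begin{proof}
After permuting the first $k$ indices, some entry $w$ in the first row of $b$ or the first column of $c$ has $dw$ independent of $dz$. Complete $z,w$ to local coordinates $(z,w,y)$ centered at $x_0$.

Apply Proposition \ref{prop:curved} with $\varphi=|w|^2$. It gives a function $f$ bounded by $1$ on $\Omega_\varphi$, with $f(z,0)=0$, and a commuting pair $(A,W)\in\overline\cW(\Omega_\varphi)$ with one-point spectrum, such that $W^2=0$ and $\|f(A,W)\|$ is as large as we please. The Schwarz inequality, applied to \eqref{eq:povm}, gives $\re A\succeq W^*W$ and $\re A\succeq WW^*$. Adding a small multiple of $I$ to $A$, we may assume $\re A\succ0$.

Let $T_\delta$ have coordinates $(\delta A,\,t\sqrt\delta\,W,\,0)$. Since $W^2=0$,
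\begin{gather*}
 a(T_\delta)=I-\delta P\otimes A+O(\delta^{3/2}),\qquad e(T_\delta)=e_0\otimes I+O(\sqrt\delta),\\
 b(T_\delta)=t\sqrt\delta\,b_1\otimes W+O(\delta),\qquad c(T_\delta)=t\sqrt\delta\,c_1\otimes W+O(\delta),
\end{gather*}
where $b_1$ and $c_1$ are the $w$-derivatives of $b$ and $c$ at $x_0$. The lower right block of $I-Q(T_\delta)^*Q(T_\delta)$ is positive definite for small $\delta$. Its Schur complement is at least
\[
 \delta\bigl(2P\otimes\re A-Kt^2\,I\otimes(W^*W+WW^*)\bigr)-o(\delta),
\]
where $K$ depends only on $e_0$, $b_1$ and $c_1$. So there is a $t>0$, independent of $(A,W)$, such that $\|Q(T_\delta)\|<1$ for all small $\delta$.

Regard $z$ and $w$ as functions on $\B$. There $|w|^2<1-|1-z|^2\le2\re z$. Hence $F=f(z/\delta,\,w/\sqrt{2\delta})$ is bounded by $1$ on $\B$, and
\[
 F(Q(T_\delta))=f\bigl(A,tW/\sqrt2\bigr)=\frac t{\sqrt2}\,f(A,W).\qedhere
\]
\end{proof}

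\begin{lemma}\label{lem:flat}
Suppose that no point of $\Sigma$ is curved. Then near $x_0$ the hypersurface $\Sigma$ contains $\{z=0\}\cap V$. On the irreducible component $V'$ of $\{z=0\}\cap V$ through $x_0$ we have $Q=I_k\oplus e$. Moreover, \eqref{eq:P} holds with a constant $P$ at all points of a nonempty Zariski open subset $U'$ of $V'\cap U$.
\end{lemma}

\begin{proof}
Consider the real analytic map $QE$ on $\Sigma$. In a complex tangent direction $\dot a=\dot b=\dot c=0$, so the right side of \eqref{eq:diff} vanishes. Hence $(I-E)\dot E=0$, which forces $\dot E=0$, and so $(QE)^{\displaystyle\cdot}=0$. In the remaining tangent direction the upper left block of $(QE)^{\displaystyle\cdot}$ is $\dot a\ne0$.

This argument applies at every point of $\Sigma$. So the level sets of $QE$ are submanifolds whose tangent spaces are the complex tangent spaces of $\Sigma$. They are therefore complex hypersurfaces of $V$. On the one through $x_0$ we have $Q=I_k\oplus e$, and near $x_0$ it coincides with $\{z=0\}\cap V$. The identity $Q=I_k\oplus e$ extends to $V'$.

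At each point of $V'$ near $x_0$ the normal form \eqref{eq:normal} holds, and hence so does \eqref{eq:P}. The matrix $P$ is Hermitian and depends holomorphically on the point, so it is constant. Let $U'$ be the set of points of $V'\cap U$ at which $dz\ne0$ on $V$. It is a connected complex manifold, and $da=-P\,dz$ extends to it by analytic continuation.
\end{proof}

\subsection{The induction}
\begin{proposition}\label{prop:induction}
Let $(V,Q)$ be admissible, let $0\le j\le3$ with $j+\dim V\ge3$, and let $U$ be a nonempty Zariski open set of regular points of $V$. For every $M$ there are a holomorphic $F:\HH^j\times\B\to\overline\D$, matrices $A_1,\dots,A_j$ with one-point spectra and $\re A_i\succ0$, and a tuple $T$ at a point of $U$, all commuting, such that
\[
 \|Q(T)\|<1,\qquad\|F(A_1,\dots,A_j,Q(T))\|>M .
\]
\end{proposition}

\begin{proof}
We use downward induction on $j$. For $j=3$, take $T$ to be a scalar point of $O\cap U$, and take the $A_i$ from Proposition \ref{prop:corner}, each increased by a small multiple of $I$.

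Let $j<3$, so that $\dim V\ge1$, and choose $\Sigma$ as in Subsection \ref{sub:generic}. If $\Sigma$ has a curved point, apply Lemma \ref{lem:curvedQ} and take $A_i=I$. Otherwise let $V'$ and $U'$ be as in Lemma \ref{lem:flat}.

Near a point of $U'$ there are coordinates $(z,y)$ on $V$ in which $V'=\{z=0\}$. Let $T'$ be a tuple on $V'$ at that point, with coordinates $Y$ and with $\|e(T')\|<1$. Let $A_0$ commute with $T'$, have one-point spectrum, and satisfy $\re A_0\succ0$. If $T_\delta$ has coordinates $(\delta A_0,Y)$, then
\[
 Q(T_\delta)=\begin{pmatrix}I-\delta P\otimes A_0+O(\delta^2)&O(\delta)\\O(\delta)&e(T')+O(\delta)\end{pmatrix}.
\]
The relevant Schur complement in $I-Q(T_\delta)^*Q(T_\delta)$ is $2\delta P\otimes\re A_0+O(\delta^2)$. Hence $\|Q(T_\delta)\|<1$ for small $\delta$.

Applied to scalars, this shows that $\{x\in U':\|e(x)\|<1\}\subset\overline O$. Since $U'$ is dense in $V'$ and $x_0\in V'$, the pair $(V',e)$ is admissible. The induction hypothesis for $(V',e)$, $U'$ and $j+1$ provides $F'$, $A_0,\dots,A_j$ and $T'$. Writing $X'$ for the lower right block of $X\in\B$, set
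\[
 F_\delta(\zeta,X)=F'\Bigl(\frac{1-X_{11}}\delta,\ \zeta,\ X'\Bigr).
\]
This function is bounded by $1$ on $\HH^j\times\B$. As $\delta\to0$,
\[
 F_\delta(A_1,\dots,A_j,Q(T_\delta))\to F'(A_0,A_1,\dots,A_j,e(T')).
\]
A sufficiently small $\delta$ completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poly}]
Take $V=U=\C^d$. If $d\ge3$, apply Proposition \ref{prop:induction} with $j=0$. If $d=2$, choose $\Sigma$ inside the strongly pseudoconvex part of the boundary. It contains no complex curve, so by Lemma \ref{lem:flat} it has a curved point, and Lemma \ref{lem:curvedQ} applies.

In either case we obtain $F:\B\to\overline\D$ and $T$ with $\|Q(T)\|<1$ and $\|F(Q(T))\|>M$. The Fej\'er means $F_n$ of the homogeneous expansion of $F$ are polynomials bounded by $1$ on $\B$, and they converge locally uniformly to $F$. Take $p=F_n\circ Q$ with $n$ large.
\end{proof}

\section{Examples and the Remaining Cases}\label{sec:examples}
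\begin{example}
Let $d\ge2$. The tuples with $\sum X_jX_j^*\prec I$ and $\sum X_j^*X_j\prec I$ form a matrix convex set whose scalar level is the Euclidean ball. By Theorem \ref{thm:main}, commuting tuples which are both row and column contractions satisfy von Neumann's inequality with no constant. By Theorem \ref{thm:poly}, no matrix polynomial defining the ball has a Schur-Agler class which spans $H^\infty$.
\end{example}

\begin{example}
The unit ball of $\ell_p^2$ has property $(*)$ for $1\le p<\infty$. So among the unit balls of $\ell_p^d$ with $d\ge2$, only the bidisc carries a matrix convex set which satisfies von Neumann's inequality with some constant.
\end{example}

\begin{example}
The basic free open sets of Agler and McCarthy \cite{AM} are the sets $\{X:\|Q(X)\|<1\}$, with $Q$ a matrix of free polynomials. Suppose the scalar level of such a set is nonempty and bounded, and $d\ge3$. By Theorem \ref{thm:poly}, some bounded holomorphic function on the scalar level is unbounded on the commuting tuples of the set.
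\end{example}

Two questions in dimension two are not settled here. The first is whether a constant exists for polyhedra other than the bidisc, for instance $\{|x_1|<1,\ |x_2|<1,\ |x_1+x_2|<1\}$. The second is whether the word ``semialgebraic'' can be removed from the first assertion of Theorem \ref{thm:one}.

\end{document}
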